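\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bN}{\bar N}
\newcommand{\HH}{\mathsf H}
\newcommand{\ee}{\mathbf e}
\newcommand{\cm}{\mathcal M}
\newcommand{\ck}{\mathcal K}
\newcommand{\cg}{\mathcal G}
\newcommand{\cb}{\mathcal B}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The endpoint Kunze--Stein phenomenon]
{The endpoint Kunze--Stein phenomenon in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a semisimple Lie group of arbitrary real rank, a sharp distributional
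estimate of Jessen--Marcinkiewicz--Zygmund type is proved for the convolution
of an $L^{p'}$ function with an $L^p$ function. It identifies the largest
rearrangement invariant space of convolutors of $L^p$. Ionescu's two rank one
endpoint theorems, on convolution of $L^{2,1}$ functions and on the
noncentered maximal operator, are extended to every rank. In each case the
exact power of the logarithm is found.
\end{abstract}

\maketitle

\section{Introduction}

Convolution on a semisimple Lie group obeys inequalities that have no
Euclidean counterpart. Let $G$ be a connected noncompact semisimple Lie group
with finite center. The Kunze--Stein phenomenon is the inclusion
\begin{equation}\label{KS}
L^s(G)*L^p(G)\subset L^p(G),\qquad 1\le s<p\le 2 .
\end{equation}
It was discovered for $SL(2,\R)$ by Kunze and Stein \cite{KuS} and proved in
general by Cowling \cite{C1}. It fails for $s=p$, and one would like to know
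what takes its place at that endpoint.

When $G$ has real rank one the answer is given by Lorentz spaces. Following
work of Lohou\'e and Rychener \cite{LR}, Cowling, Meda and Setti (see
\cite{C2}) showed that
\begin{equation}\label{CMS}
L^{p,1}(G)*L^p(G)\subset L^p(G),\qquad 1<p<2,
\end{equation}
and Ionescu \cite{I1} proved the limiting inclusion
\begin{equation}\label{Ion}
L^{2,1}(G)*L^{2,1}(G)\subset L^{2,\infty}(G).
\end{equation}
He also proved that, in rank one, the noncentered Hardy--Littlewood maximal
operator of the symmetric space $G/K$ is of restricted weak type $(2,2)$.

All three statements are false in higher rank and, to our knowledge, their
correct forms have remained unknown. Sharp results are available under extra
assumptions. Herz \cite{He} computed the convolution norms of nonnegative
bi-$K$-invariant functions. Cowling, Haagerup and Howe \cite{CHH} bounded
$K$-finite matrix coefficients pointwise. For general functions there are
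estimates of means over $K\times K$ \cite{C3}, and estimates in terms of the
diameter of the support \cite{He,CPS}; these are not rearrangement invariant.
The noncentered maximal operator is known to be bounded on $L^p$ for $p>2$ in
every rank \cite{I2}.

The passage from rank one to rank $r$ resembles the passage from cubes to
rectangles in $\R^r$. There the weak type $(1,1)$ inequality gives way to the
$L(\log L)^{r-1}$ estimate of Jessen, Marcinkiewicz and Zygmund \cite{JMZ}.
Our plan parallels the treatment of the multilinear strong maximal function
by Grafakos, Liu, P\'erez and Torres \cite{GLPT}. They take a distributional
estimate, rather than a norm estimate, as the basic endpoint statement. They
prove it by discarding rectangles until the overlap is controlled, using the
covering lemma of C\'ordoba and Fefferman \cite{CF}, and they recover norm
inequalities from it afterwards. Our steps come in the same order. Since our
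functions are arbitrary, there are no rectangles to select. The covering lemma
has its counterpart in an overlap lemma (Lemma~\ref{overlap}), which reads
off the ``side lengths'' of a function at a point from its integrals along
$r$ lines.

Let $r$ be the real rank of $G$ and let $d$ be the number of indivisible
positive roots, counted without multiplicity. For $SL(n,\R)$, for instance,
$r=n-1$ and $d=n(n-1)/2$. We prove three results.

\medskip
1. If $\|u\|_p=\|v\|_{p'}=1$ and $0<\la<1$, the set $\{|v*u|>\la\}$ has
measure at most $C\la^{-p'}\log^{\gamma}(e/\la)$. Here $\gamma=r-1$ for
$1<p<2$, and $\gamma=2d+r-1$ for $p=2$ (Theorem~\ref{dist}). This gives the
optimal rearrangement invariant space that can replace $L^s$ in \eqref{KS}
(Theorem~\ref{optimal}).

2. For characteristic functions, \eqref{Ion} holds in every rank up to a
logarithm raised to the power $d+(r-3)/2$, and this power is sharp
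(Theorem~\ref{trilinear}).

3. The noncentered maximal operator satisfies a restricted weak type $(2,2)$
estimate with the factor $\log^{2d-2}(e/\la)$, and this power is sharp
(Theorem~\ref{maximal}). A covering lemma for balls follows
(Corollary~\ref{covering}). Here we also use the Tauberian condition (A) and
the scattered families of \cite[Section 5]{GLPT}, which go back to Jawerth
and Torchinsky.

\medskip
The convolution estimates are stated in Section~\ref{s2} and the maximal
estimate in Section~\ref{s3}. Section~\ref{s4} contains the overlap lemma and
two further tools. The convolution estimates are proved in Section~\ref{s5}
and the maximal estimate in Section~\ref{s6}.

\section{Endpoint estimates for convolution}\label{s2}

\subsection{Notation}
The structure theory that we use can be found in \cite{Hel,Kn}. Let $G=KAN$ be
an Iwasawa decomposition, and write $g\in\kappa(g)\exp\HH(g)N$ with
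$\kappa(g)\in K$. The Lie algebra $\fa$ of $A$ carries the Killing inner
product. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $\bN$
be the group opposite to $N$. The simple roots are $\al_1,\dots,\al_r$, and
$\rho$ is half the sum of the positive roots, with multiplicities. Note that
$d\ge r$, and that $d=1$ when $r=1$.

For $H\in\fa$, the automorphism $\delta_Hy=\exp(H)\,y\exp(-H)$ of $\bN$ has
Jacobian $e^{-2\rho(H)}$. We write the elements of $S=\bN A$ as $s=x\exp H$,
so that $ds=e^{2\rho(H)}dx\,dH$ is a left Haar measure. Compact groups have
measure one, and Haar measure on $G$ is given by
\begin{equation}\label{haar}
\int_Gf(g)\,dg=\int_K\int_Sf(sk^{-1})\,ds\,dk .
\end{equation}
Given $z\in\mathbb C$, a function $\xi$ on $K/M$ is extended to $G$ by
\[
\xi^{[z]}(g)=\xi(\kappa(g))\,e^{-2z\rho(\HH(g))}.
\]
With a suitable normalization of the measure on $\bN$, every $\mu\ge0$ on
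$K/M$ satisfies
\begin{equation}\label{density}
\int_K\mu^{[1]}(gk)\,dk=\int_{\bN}\mu^{[1]}(gy)\,dy=\int_K\mu(k)\,dk,
\qquad g\in G .
\end{equation}

We write $\|f\|_{Cv_p}$ for the norm of $u\mapsto f*u$ on $L^p(G)$, and we set
$\check f(g)=f(g^{-1})$. Since $\|f\|_{Cv_{p'}}=\|\check f\|_{Cv_p}$, only
$p\le2$ needs to be considered. The constants $c$ and $C$, and those implicit
in $\approx$, depend only on $G$ unless a subscript indicates otherwise.

\subsection{The distributional estimate and the optimal space}
Put
\[
\gamma_p=r-1\quad\text{for }1<p<2,\qquad\qquad \gamma_2=2d+r-1 .
\]

\begin{theorem}\label{dist}
Let $1<p\le2$ and $\|u\|_{L^p(G)}=\|v\|_{L^{p'}(G)}=1$. Then for $0<\la<1$,
\[
\big|\{g\in G:\ |v*u(g)|>\la\}\big|\le C_p\,\la^{-p'}\log^{\gamma_p}(e/\la).
\]
\end{theorem}

Let $f$ be a function on $G$ such that $\{|f|>t\}$ has finite measure for
every $t>0$. Define
\[
\Lambda_p(f)=\int_0^\infty\Psi_p\big(|\{|f|>t\}|\big)\,dt,\qquad
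\Psi_p(t)=\min\{t,t^{1/p}\}\log^{\gamma_p/p'}(e+t).
\]
We rearrange $f$ along the sets
\[
\Omega_T=K\exp\{H\in\overline{\fa^+}:\ 2\rho(H)<T\}K .
\]
That is, we put $f^\sharp=\int_0^\infty\chi_{\Omega_{T(t)}}\,dt$, where $T(t)$
is determined by $|\Omega_{T(t)}|=|\{|f|>t\}|$. The functions $f^\sharp$ and
$|f|$ are equimeasurable.

\begin{theorem}\label{optimal}
For $1<p\le2$,
\[
\|f\|_{Cv_p}\le C_p\,\Lambda_p(f)\qquad\text{and}\qquad
\Lambda_p(f)\le C_p\,\|f^\sharp\|_{Cv_p}.
\]
Thus $\{f:\Lambda_p(f)<\infty\}$ is the largest rearrangement invariant space
of convolutors of $L^p(G)$. The exponent $\gamma_p$ in Theorem~\ref{dist}
cannot be lowered.
\end{theorem}

For $r=1$ and $p<2$ this recovers \eqref{CMS}. The case $p=2$ gives the sharp
form of the statement that tempered matrix coefficients lie in
$L^{2+\ep}(G)$. No $K$-finiteness is required.

\begin{corollary}\label{tempered}
Let $\pi$ be a unitary representation of $G$ that is weakly contained in the
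regular representation. For all unit vectors $\xi,\eta$ and all $0<\la<1$,
\[
\big|\{g:\ |\langle\pi(g)\xi,\eta\rangle|>\la\}\big|
\le C\la^{-2}\log^{2d+r-1}(e/\la).
\]
\end{corollary}

\subsection{The restricted weak type estimate}
When all three functions are characteristic functions, the case $p=2$ of
Theorem~\ref{optimal} improves by exactly one logarithm.

\begin{theorem}\label{trilinear}
For all sets $E_1,E_2,E_3\subset G$ of finite measure,
\[
\int_{E_3}\chi_{E_1}*\chi_{E_2}\le
C\,\big(|E_1||E_2||E_3|\big)^{1/2}\,
\log^{\,d+\frac{r-3}2}\big(e+\min_i|E_i|\big).
\]
For every large $t$ there are sets of positive finite measure, with $|E_1|=t$,
for which the left side is at least
$c\,(|E_1||E_2||E_3|)^{1/2}(\log t)^{d+(r-3)/2}$.
\end{theorem}

For $r=1$ the exponent vanishes and the inequality is Ionescu's theorem
\eqref{Ion}. We prove it for $r\ge2$.

\section{The endpoint estimate for the noncentered maximal function}\label{s3}

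Give $X=G/K$ the Riemannian metric induced by the Killing form, and let $o$ be
the base point. The noncentered maximal operator is
\[
\cm f(w)=\sup_{B\ni w}\frac1{|B|}\int_B|f| ,
\]
where $B$ runs over all open geodesic balls containing $w$. Ionescu \cite{I2}
proved that $\cm$ is bounded on $L^p(X)$ for $p>2$. We use only the following
consequence, which is condition (A) of \cite{GLPT} for the basis of balls:
\begin{equation}\label{tauber}
|\{\cm\chi_E>\theta\}|\le C_\theta|E|,\qquad 0<\theta<1 .
\end{equation}

\begin{theorem}\label{maximal}
For all measurable $U\subset X$ and all $0<\la<1$,
\[
|\{\cm\chi_U>\la\}|\le C\,\la^{-2}\log^{2d-2}(e/\la)\,|U| .
\]
If $r\ge2$, the exponent $2d-2$ cannot be lowered. In particular, $\cm$ is of
restricted weak type $(2,2)$ if and only if $r=1$.
\end{theorem}

In \cite{I2} the $L^p$ bounds are used to obtain a covering lemma with overlap
in $L^q$ for $q<2$. Its endpoint form is as follows.

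\begin{corollary}\label{covering}
Every finite family of balls in $X$, with union $O$, has a subfamily $\{B_j\}$
such that $|O|\le C\,|\bigcup_jB_j|$ and
\[
\Big|\Big\{\sum_j\chi_{B_j}>t\Big\}\Big|\le C\,t^{-2}\log^{2d-2}(e+t)\,|O|,
\qquad t\ge1 .
\]
\end{corollary}

\section{Some lemmas}\label{s4}

\subsection{The overlap lemma}
For a function $\nu$ on $\bN$ and $s=x\exp H\in S$, put
\[
\nu^s(y)=e^{-2\rho(H)}\,\nu(x\,\delta_Hy).
\]
Then $\|\nu^s\|_1=\|\nu\|_1$. If $G=SL(2,\R)^r$, then $\bN=\R^r$ and the maps
$y\mapsto x\,\delta_Hy$ take the unit cube to all rectangles with sides
parallel to the axes. The next lemma says that, once a part of size $\ep$ is
discarded, only $\log^{r-1}(1/\ep)$ shapes of a given volume can join two
given points. This is the same relation between exceptional set and overlap as
in \cite{CF}.

\begin{lemma}\label{overlap}
Let $\mu,\nu\ge0$ be integrable Borel functions on $\bN$, and let
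$0<\ep<1/2$. There are sets $\cg_s,\cb_s',\cb_s''$ covering $\bN$, and
depending measurably on $s\in S$, such that
\begin{equation}\label{bad}
\int_{\cb_s'}\nu^s\le(r+1)\ep\|\mu\|_1,\qquad
\int_{\cb_s''}\mu\le(r+1)\ep\|\nu\|_1 ,
\end{equation}
and such that every Borel function $\Theta\ge0$ on $\bN\times[0,\infty)$
satisfies
\begin{equation}\label{good}
\int_S\int_{\cg_s}\Theta\big(y,\nu^s(y)\big)\,dy\,ds\le
C\log^{r-1}(1/\ep)\,\|\nu\|_1
\int_0^\infty\!\!\int_{\bN}\Theta(y,t)\,dy\,\frac{dt}{t^2}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a nonzero vector $X_i$ in the root space of $-\al_i$. For a function
$\phi\ge0$ on $\bN$, set $\phi_0=\phi$ and
\[
\phi_i(y)=\int_\R\phi(y\exp\tau X_i)\,d\tau,\qquad 1\le i\le r .
\]
Define
\[
\cb_s'=\bigcup_{i=0}^r\{(\nu^s)_i\le\ep\mu_i\},\qquad
\cb_s''=\bigcup_{i=0}^r\{\mu_i\le\ep(\nu^s)_i\},
\]
and let $\cg_s$ be the complement of $\cb_s'\cup\cb_s''$.

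For $i\ge1$ the set $\{(\nu^s)_i\le\ep\mu_i\}$ is a union of cosets
$y\exp(\R X_i)$. Integrating first along these cosets, we see that the
integral of $\nu^s$ over this set is at most $\ep\|\mu\|_1$. The same bound is
obvious for $i=0$. This proves the first inequality in \eqref{bad}, and the
second is symmetric.

Now let $y\in\cg_s$, where $s=x\exp H$, and put $w=x\,\delta_Hy$. All the
numbers $\mu_i(y)$ and $(\nu^s)_i(y)$ are finite and positive, and for each
$i$ their ratio lies in $(\ep,1/\ep)$. Since
$\delta_H\exp(\tau X_i)=\exp(e^{-\al_i(H)}\tau X_i)$, we have
\[
\frac{(\nu^s)_i(y)}{\nu^s(y)}=e^{\al_i(H)}\,\frac{\nu_i(w)}{\nu(w)},
\qquad 1\le i\le r .
\]
Therefore
\begin{equation}\label{shape}
\Big|\al_i(H)-\log\frac{\mu_i(y)\,\nu(w)}{\mu(y)\,\nu_i(w)}\Big|
<2\log(1/\ep),\qquad 1\le i\le r .
\end{equation}

On the left side of \eqref{good} we change variables from $x$ to $w$. For
fixed $y$ and $H$ this preserves measure. We then fix $y$ and $w$ and
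integrate in $H$, using the linear coordinates
$\al_1,\dots,\al_{r-1},2\rho$. By \eqref{shape}, each of the first $r-1$
coordinates is confined to an interval of length $4\log(1/\ep)$. In the last
coordinate we substitute $t=\nu^s(y)=e^{-2\rho(H)}\nu(w)$, which turns
$e^{2\rho}\,d(2\rho)$ into $\nu(w)\,t^{-2}dt$. Integration in $y$ and $w$
gives \eqref{good}.
\end{proof}

From now on $1<p<2$ and $q=p'$, unless stated otherwise, and $\Gamma$ denotes
one of the two functions
\begin{equation}\label{Gamma}
\Gamma(a,t)=a^{1/p}t^{1/q},\qquad\qquad \Gamma(a,t)=\min\{a,t\}.
\end{equation}
Both are nondecreasing in each variable, homogeneous of degree one, and at
most $a^{1/p}t^{1/q}$. We combine Lemma~\ref{overlap} with a Marcinkiewicz
truncation at a height depending on $\la$.

\begin{proposition}\label{onS}
Let $\mu,\nu\ge0$ be integrable on $\bN$, and put $m=\|\mu\|_1+\|\nu\|_1$.
Suppose that $0<b<\infty$ and
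\begin{equation}\label{bcond}
\int_{\bN}\Gamma(\mu(y),t)\,dy\le b\,t^{1/q}\qquad\text{for all }t>0 .
\end{equation}
Then for $0<\la\le m$,
\[
\Big|\Big\{s\in S:\int_{\bN}\Gamma(\mu,\nu^s)\,dy>\la\Big\}\Big|
\le C\,\|\nu\|_1\Big(\frac{3b}\la\Big)^q
\Big(q\log\frac{3m}\la\Big)^{r-1}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{overlap} with $(r+1)\ep=(\la/3m)^q$. By H\"older's inequality
and \eqref{bad}, and since $q\ge p$,
\[
\int_{\cb_s'\cup\cb_s''}\Gamma(\mu,\nu^s)\le
\big((r+1)\ep\big)^{1/q}\|\mu\|_1+\big((r+1)\ep\big)^{1/p}\|\nu\|_1
\le\frac\la3 .
\]
Let $t_0=(\la/3b)^q$. By \eqref{bcond}, the set $\{\nu^s\le t_0\}$ also
contributes at most $\la/3$ to the integral. Hence, for every $s$ in the set
to be estimated, the integral over $\cg_s\cap\{\nu^s>t_0\}$ exceeds $\la/3$.

We use Chebyshev's inequality and then \eqref{good}, with
$\Theta(y,t)=\Gamma(\mu(y),t)\chi_{\{t>t_0\}}$. The measure in question is at
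most
\[
\frac3\la\,C\log^{r-1}(1/\ep)\,\|\nu\|_1\int_{t_0}^\infty b\,t^{1/q-2}\,dt
=Cp\,\log^{r-1}(1/\ep)\,\|\nu\|_1\Big(\frac{3b}\la\Big)^q .
\]
Since $p<2$ and $\log(1/\ep)\le Cq\log(3m/\la)$, the result follows.
\end{proof}

\subsection{Intertwining integrals}
The number $b$ will be controlled by the operators
\[
I_z\xi(k)=\int_{\bN}\xi^{[z]}(ky)\,dy
=\int_{\bN}\xi(k\kappa(y))\,e^{-2z\rho(\HH(y))}\,dy .
\]
This is the standard intertwining integral of the spherical principal series,
at the parameter $(2z-1)\rho$. We use two classical facts.

(i) The integral $\mathbf c(z)=I_z1$ converges absolutely for $\re z>1/2$. By
the Gindikin--Karpelevich formula \cite[Chapter IV, \S6]{Hel} and Stirling's
formula, it continues meromorphically to $\mathbb C$ and
\[
|\mathbf c(z)|\le C\Big|\frac{2z}{2z-1}\Big|^d,\qquad \tfrac12\le\re z\le1 .
\]

(ii) If $\xi$ is $K$-finite, then $I_z\xi$ continues meromorphically to
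$\mathbb C$, and $\|I_z\xi\|_2=|\mathbf c(z)|\,\|\xi\|_2$ for $\re z=1/2$,
$z\ne1/2$. This is the unitarity of the normalized intertwining operators; see
\cite{Sch}, \cite{KnS} and \cite[Chapters VII and XIV]{Kn}.

The use of complex interpolation in this setting goes back to \cite{KuS} and
\cite{C1}. We include the proof of the next lemma because we need the
dependence of the bound on $z$.

\begin{lemma}\label{HLS}
If $\re z=1/p$, then
\[
\|I_z\xi\|_{L^{q}(K/M)}\le C\Big|\frac{2z}{2z-1}\Big|^d\|\xi\|_{L^p(K/M)} .
\]
\end{lemma}

\begin{proof}
Let $J_z=\big(\frac{2z-1}{2z}\big)^dI_z$. Let $\xi,\eta$ be $K$-finite unit
vectors in $L^2(K/M)$, and put $\Phi(z)=\langle J_z\xi,\eta\rangle$. By (i) and
(ii), $|\Phi|\le C$ on the line $\re z=1/2$; in particular $\Phi$ has no poles
there. For $1/2<\re z\le1$, Minkowski's inequality gives
\[
|\Phi(z)|\le\mathbf c(\re z)\le C(\re z-1/2)^{-d}.
\]

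Fix $\tau\in\R$ and let $z_\pm=1/2+i(\tau\pm1)$. The function
$(z-z_+)^d(z-z_-)^d\Phi(z)$ is bounded by $C$ on the boundary of the rectangle
$1/2\le\re z\le1$, $|\operatorname{Im}z-\tau|\le1$. By the maximum principle,
$|\Phi|\le C$ on the segment of the rectangle where
$\operatorname{Im}z=\tau$.

Since $K$-finite vectors are dense, $J_z$ is a uniformly bounded family of
operators on $L^2(K/M)$ for $1/2\le\re z\le1$. It is weakly continuous on this
strip and holomorphic inside it. For $\re z=1$, \eqref{density} gives
$\|J_z\xi\|_\infty\le\|\xi\|_1$. The lemma follows from Stein's interpolation
theorem \cite{St}, applied to the vertical translates of this family.
\end{proof}

The following estimate is the source of the gain in Theorem~\ref{trilinear}.

\begin{lemma}\label{mellin}
Let $d\ge2$ and $2<q\le3$. For $0\le\mu\in L^1(K/M)$, put
\[
b(k)=\sup_{t>0}\ t^{-1/q}\int_{\bN}\min\{\mu^{[1]}(ky),t\}\,dy .
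\]
Then $\|b\|_{L^q(K)}\le C(q-2)^{1-d}\|\mu\|_1^{1/p}$.
\end{lemma}

\begin{proof}
Write $z=1/p+i\tau$. By Mellin inversion,
\[
\min\{a,t\}=\frac1{2\pi}\int_\R\frac{a^zt^{1-z}}{z(1-z)}\,d\tau,
\qquad a\ge0,\ t>0 .
\]
We have $(\mu^{[1]})^z=(\mu^z)^{[z]}$, and $I_{1/p}(\mu^{1/p})(k)<\infty$ for
almost every $k$. For such $k$, Fubini's theorem gives
\[
b(k)\le\frac1{2\pi}\int_\R\frac{|I_z(\mu^z)(k)|}{|z(1-z)|}\,d\tau .
\]
Note that $\|\mu^z\|_p=\|\mu\|_1^{1/p}$ and $|2z-1|\approx q-2+|\tau|$. By
Minkowski's inequality and Lemma~\ref{HLS},
\[
\|b\|_q\le C\|\mu\|_1^{1/p}\int_\R
\Big(1+\frac1{(q-2+|\tau|)^d}\Big)\frac{d\tau}{1+\tau^2}.
\]
The last integral is at most $C(q-2)^{1-d}$, because $d\ge2$.
\end{proof}

\subsection{Integrating a distributional estimate}

\begin{lemma}\label{integrate}
Let $q>1$, $\gamma\ge0$ and $D>0$. Suppose that $0\le\phi\le1$ and
$|\{\phi>\la\}|\le D\la^{-q}\log^\gamma(e/\la)$ for $0<\la<1$. Then every set
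$E$ of finite measure satisfies
\[
\int_E\phi\le C_{q,\gamma}\,D^{1/q}|E|^{1/q'}\log^{\gamma/q}(e+|E|/D).
\]
\end{lemma}

\begin{proof}
Assume $|E|>0$, and let $\la_0=(D/|E|)^{1/q}\log^{\gamma/q}(e+|E|/D)$. We must
show that $\int_E\phi\le C_{q,\gamma}\la_0|E|$, which is obvious if
$\la_0\ge1$. Otherwise
\[
\int_E\phi\le\la_0|E|+D\log^\gamma(e/\la_0)\int_{\la_0}^\infty\la^{-q}\,d\la ,
\]
and it remains to note that $\log(e/\la_0)\le2\log(e+|E|/D)$.
\end{proof}

\section{Proofs of the convolution estimates}\label{s5}

\subsection{Reduction to the boundary}
We begin with Herz's majorization principle \cite{He}. For $0\le f\in L^1(G)$,
let $\mu_f$ be the density, with respect to $dk$, of the image of $f\,dg$
under $G\to G/P=K/M$. Then $\|\mu_f\|_1=\|f\|_1$, and the density associated
with $f(g^{-1}\,\cdot)$ is $k\mapsto\mu_f^{[1]}(g^{-1}k)$.

The number $\mu_f(k)$ is the integral of $f$ over $kP$ against a positive
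measure. Hence $\mu_{\Gamma(f,h)}\le\Gamma(\mu_f,\mu_h)$, by H\"older's
inequality for the first function in \eqref{Gamma} and by monotonicity for the
second. Thus
\[
\phi(g):=\int_G\Gamma\big(f(g^{-1}g'),h(g')\big)\,dg'
\le\int_K\Gamma\big(\mu_f^{[1]}(g^{-1}k'),\mu_h(k')\big)\,dk' .
\]
Let $g=sk^{-1}$. Since $\Gamma$ is homogeneous of degree one, we may apply
\eqref{density}, with the element $s$, to the last integrand. This gives
\[
\phi(sk^{-1})\le\int_{\bN}\Gamma\big(\mu_f^{[1]}(ky),\mu_h^{[1]}(sy)\big)\,dy .
\]
If $\nu$ is the restriction of $\mu_h^{[1]}$ to $\bN$, then
$\mu_h^{[1]}(sy)=\nu^s(y)$. By \eqref{density}, $\|\nu\|_1=\|h\|_1$, and
$y\mapsto\mu_f^{[1]}(ky)$ has integral $\|f\|_1$ for every $k$.

We now apply Proposition~\ref{onS} for each $k$ and integrate by means of
\eqref{haar}. With $m=\|f\|_1+\|h\|_1$ and $0<\la\le m$, we obtain
\begin{equation}\label{main}
|\{\phi>\la\}|\le C\,\|h\|_1\Big(\frac{3\|b\|_{L^q(K)}}\la\Big)^q
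\Big(q\log\frac{3m}\la\Big)^{r-1},
\end{equation}
where
\[
b(k)=\sup_{t>0}\ t^{-1/q}\int_{\bN}\Gamma\big(\mu_f^{[1]}(ky),t\big)\,dy .
\]

\subsection{The proofs}
In the rest of the article, $L=\log(e/\la)$.

\begin{proof}[\textbf{Proof of Theorem \ref{dist}}]
First let $p<2$. Take $\Gamma(a,t)=a^{1/p}t^{1/q}$, $f=|\check u|^p$ and
$h=|v|^q$. Then $|v*u|\le\phi$ and $b=I_{1/p}(\mu_f^{1/p})$. By \eqref{main}
and Lemma~\ref{HLS},
\begin{equation}\label{explicit}
|\{|v*u|>\la\}|\le\Big(\frac{Cq}{q-2}\Big)^{dq}\la^{-q}L^{r-1}.
\end{equation}

Now let $\|u\|_2=\|v\|_2=1$. Choose $q=2+1/L$ and $p=q'$. H\"older's
inequality gives
\[
|v*u|\le\big(|v|^{2/q}*|u|^{2/p}\big)^{p/2}.
\]
We apply \eqref{explicit} to the convolution on the right, at the level
$\la^{2/p}$. Since $q\le3$ and $q/p=q-1$, we get
\[
|\{|v*u|>\la\}|\le C\,L^{dq}\,\la^{-2(q-1)}L^{r-1}.
\]
Both $L^{1/L}$ and $\la^{-1/L}$ are at most $e$, so the right side is at most
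$C\la^{-2}L^{2d+r-1}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{optimal}}]
Here $1<p\le2$. Let $u,v\ge0$ satisfy $\|u\|_p=\|v\|_{p'}=1$. Then
$v*\check u\le1$ and $\int_G(\chi_E*u)\,v=\int_Ev*\check u$. Hence
Theorem~\ref{dist} and Lemma~\ref{integrate} give
\begin{equation}\label{sets}
\|\chi_E\|_{Cv_p}\le C_p\Psi_p(|E|).
\end{equation}
The first inequality of the theorem follows from
$|f|=\int_0^\infty\chi_{\{|f|>t\}}\,dt$.

For the second, consider the spherical functions
\[
\varphi_p(g)=\int_Ke^{-2\rho(\HH(g^{-1}k))/p}\,dk .
\]
Herz \cite{He} proved that $\|f\|_{Cv_p}=\int_Gf\varphi_p$ for every
nonnegative bi-$K$-invariant $f$. By the definition of $f^\sharp$, it is
therefore enough to show that
\begin{equation}\label{lower}
\int_{\Omega_T}\varphi_p\ge c_p\Psi_p(|\Omega_T|).
\end{equation}
This is clear for bounded $T$, since $\varphi_p$ is positive and continuous.

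Let $H\in\overline{\fa^+}$. By \eqref{density},
\[
\varphi_p(\exp H)=e^{-2\rho(H)/p'}\int_{\bN}
e^{-2\rho(\HH(y))/p}\,e^{-2\rho(\HH(\delta_Hy))/p'}\,dy
\ge c\,e^{-2\rho(H)/p'},
\]
as one sees by restricting $y$ to a compact set. For $p=2$ we use Anker's
estimate \cite{An}
\begin{equation}\label{anker}
\varphi_2(\exp H)\approx e^{-\rho(H)}\prod_\al(1+\al(H)),
\end{equation}
where the product runs over the $d$ indivisible positive roots.

In Cartan coordinates, the density of Haar measure is at most
$Ce^{2\rho(H)}$. It is comparable to $e^{2\rho(H)}$ when $\al_i(H)\ge1$ for
all $i$. So $|\Omega_T|\approx T^{r-1}e^T$ for large $T$. Moreover, a fixed
proportion of $\Omega_T$ consists of points with $\al_i(H)\ge cT$ for all $i$.
It follows that
\[
\int_{\Omega_T}\varphi_p\ge c\,T^{r-1}e^{T/p},\qquad
\int_{\Omega_T}\varphi_2\ge c\,T^{d+r-1}e^{T/2}.
\]
These are the estimates \eqref{lower} for $p<2$ and $p=2$ respectively.
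Finally, a smaller exponent in Theorem~\ref{dist} would give a smaller
exponent in \eqref{sets}, and this would contradict \eqref{lower}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{tempered}}]
Let $E$ be a subset of finite measure of the set to be estimated. There is a
function $f$ with $|f|=\chi_E$ such that
\[
\la|E|\le\langle\pi(f)\xi,\eta\rangle\le\|f\|_{Cv_2}
\le C|E|^{1/2}\log^{\gamma_2/2}(e+|E|).
\]
Solving for $|E|$ gives $|E|\le C\la^{-2}L^{\gamma_2}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{trilinear}}]
We first prove the inequality. As noted above, we may assume $r\ge2$, so that
$d\ge2$. The left side equals the value of
$\chi_{E_1}*\chi_{E_2}*\chi_{E_3^{-1}}$ at the identity, and this is invariant
under cyclic permutation of the three factors. We may therefore assume that
$E_1$ has the smallest measure, and that this measure is positive.

Put $\sigma=(|E_2||E_3|)^{1/2}$. Take $\Gamma=\min$, $f=\chi_{E_2}/\sigma$ and
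$h=\chi_{E_3}/\sigma$. Then $\|f\|_1\|h\|_1=1$, and
\[
\phi(g)=\frac{|gE_2\cap E_3|}\sigma\le\min\{\|f\|_1,\|h\|_1\}\le1,\qquad
\int_{E_3}\chi_{E_1}*\chi_{E_2}=\sigma\int_{E_1}\phi .
\]
Let $0<\la<1$, and suppose that $\{\phi>\la\}$ is not empty. Then $\|f\|_1$
and $\|h\|_1$ both exceed $\la$, so both are less than $1/\la$. In particular
$2\le m\le2/\la$. We apply \eqref{main} and Lemma~\ref{mellin} with
$q=2+1/L$, and obtain
\[
|\{\phi>\la\}|\le C\,\|h\|_1\|f\|_1^{q-1}\,L^{(d-1)q}\,\la^{-q}L^{r-1}
\le C\la^{-2}L^{2d+r-3}.
\]
In the last step we used
$\|h\|_1\|f\|_1^{q-1}=\|f\|_1^{1/L}\le\la^{-1/L}\le e$. The inequality now
follows from Lemma~\ref{integrate}.

It remains to prove sharpness. Let $E_1=\Omega_T$ have large measure $t$, and
let $D$ be the best constant such that
\[
\int_{E_3}\chi_{E_1}*\chi_{E_2}\le D\,(|E_2||E_3|)^{1/2}
\]
for all $E_2,E_3$. The left side is also at most $t\min\{|E_2|,|E_3|\}$. For
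$u,v\ge0$ with $\|u\|_2=\|v\|_2=1$, write
\[
\int_G(\chi_{E_1}*u)\,v=\int_\R\Big(e^\theta\int_0^\infty
\int_{\{v>e^\theta a\}}\chi_{E_1}*\chi_{\{u>a\}}\ a\,da\Big)\,d\theta .
\]
By the first bound and the Cauchy--Schwarz inequality, the expression in
parentheses is at most $D/2$. By the second bound it is at most
$te^{-|\theta|}/2$. Hence $\|\chi_{E_1}\|_{Cv_2}\le D\log t+1$. Comparing this
with \eqref{lower}, we find
\[
D\ge c\,t^{1/2}(\log t)^{\gamma_2/2-1}=c\,t^{1/2}(\log t)^{d+(r-3)/2}.
\qedhere
\]
\end{proof}

\section{Proof of the endpoint estimate for $\cm$}\label{s6}

As in the work of Str\"omberg \cite{Str} and Ionescu \cite{I2}, we use Iwasawa
coordinates. We shall bound the average of $f$ over a ball by an operator
$\mathcal Tf$, but only on a fixed proportion of a slightly larger ball.
Condition \eqref{tauber} then takes care of the remaining points.

\subsection{Averages over balls}
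Identify $X$ with $S$ by $s\mapsto so$, and its measure with $ds$. A Borel
function $F\ge0$ on $S$ is extended to the open set $\bN P=SMN$ by
$\widetilde F(smn)=F(s)$, and by zero to the rest of $G$. Since
$\kappa(y)\in y\exp(-\HH(y))N$, formula \eqref{density} gives
\begin{equation}\label{Kavg}
\int_K\widetilde F(sk\exp Z)\,dk=
\int_{\bN}F\big(sy\exp(Z-\HH(y))\big)\,e^{-2\rho(\HH(y))}\,dy
\end{equation}
for $s\in S$ and $Z\in\fa$. We also note that
\begin{equation}\label{shift}
\|F(\,\cdot\,\exp(-H))\|_{L^{3/2}(S)}=e^{4\rho(H)/3}\|F\|_{L^{3/2}(S)} .
\end{equation}
Call $F$ \emph{moderate} if, for every $\beta>0$, we have
$F(s\exp H)\le C_\beta F(s)$ whenever $|H|\le\beta$. For the moderate
functions that occur below, $C_\beta$ depends only on $G$ and $\beta$.

Let $\ee\in\fa$ be the unit vector with $\rho(\ee)=|\rho|$, and let $Z^\perp$
denote the component of $Z$ orthogonal to $\ee$. For $R\ge1$ put
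\[
\Delta_R=\{Z\in\fa:\ R-1\le\langle Z,\ee\rangle\le R,\ |Z^\perp|\le\sqrt R\}.
\]
A ball of radius $R\ge1$ has volume \cite{Str}
\begin{equation}\label{volume}
V_R\approx R^{(r-1)/2}e^{2|\rho|R}\approx\int_{\Delta_R}e^{2\rho(Z)}\,dZ .
\end{equation}

For a bounded Borel function $f\ge0$ on $S$, define
\[
\cm^\perp f(s)=\sup_{t\ge1}\ t^{1-r}\int_{Y\perp\ee,\ |Y|\le t}f(s\exp Y)\,dY ,
\]
with $\cm^\perp f=f$ if $r=1$, and
\[
\mathcal Ff(s)=\int_\R(1+|\tau|)^{(r-1)/2}e^{-2|\rho||\tau|}\,
\cm^\perp f\big(s\exp(-\tau\ee)\big)\,d\tau .
\]
The function $\mathcal Ff$ is moderate. By the Hardy--Littlewood theorem and
\eqref{shift}, $\mathcal F$ is bounded on $L^{3/2}(S)$ and on $L^\infty(S)$.

\begin{lemma}\label{ball}
For $s\in S$, $R\ge1$ and $Z\in\Delta_R$,
\[
\frac1{V_R}\int_{B(so,R)}f\le C\int_K\widetilde{\mathcal Ff}(sk\exp Z)\,dk .
\]
\end{lemma}

\begin{proof}
Recall that $\dist(o,go)\ge|\HH(g)|$ and $\HH(y\exp H)=\HH(y)+H$. After a
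translation in $H$, it follows that
\[
\int_{B(so,R)}f\le\int_{\bN}\int_{|H|\le R}
f\big(sy\exp(H-\HH(y))\big)\,e^{2\rho(H)}\,dH\ e^{-2\rho(\HH(y))}\,dy .
\]
In the inner integral write $H=Z-\tau\ee+Y$ with $Y\perp\ee$. The condition
$|H|\le R$ forces $\tau\ge-1$ and $|H^\perp|^2\le2R(1+\tau)$. Hence
$|Y|\le3\sqrt{R(1+|\tau|)}$. Also $e^{2\rho(H)}\le e^{2|\rho|(R-\tau)}$. By
\eqref{volume}, the inner integral is therefore at most
$CV_R\,\mathcal Ff(sy\exp(Z-\HH(y)))$. Now use \eqref{Kavg}.
\end{proof}

\subsection{Reduction to rank one}
For a simple root $\al$, let $P_\al\supset P$ be the parabolic subgroup whose
Levi factor has the single simple root $\al$. Let $N^\al$ be its unipotent
radical, and put $K_\al=K\cap P_\al$ and $\bN_\al=\bN\cap P_\al$. Then
\[
P_\al=K_\al P=\bN_\al AK_\al N^\al .
\]
Let $H_\al$ be the multiple of the coroot of $\al$ that satisfies
$\rho(H_\al)=1$.

Fix compact neighborhoods of the identity $Q\subset\bN$ and
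$Q_\al\subset\bN_\al$. Define
\[
\cm_0F(x\exp H)=\sup_{H'\in\fa}\int_QF\big(x\,\delta_{H'}(y)\exp H\big)\,dy ,
\]
and define $\cm_\al$ in the same way, with $Q_\al$ in place of $Q$. Different
neighborhoods give comparable operators. These operators act in the variable
$x$ alone, so they commute with right translations by $A$ and preserve
moderate functions. In coordinates of the second kind given by root vectors,
each of them is dominated by a composition of one-dimensional
Hardy--Littlewood operators (compare \cite{Ko}). They are therefore bounded on
$L^{3/2}(S)$ and on $L^\infty(S)$. Finally, let
\[
\ck_\al F(s)=\sum_{h=0}^\infty e^{-h}\,\cm_\al F\big(s\exp(-hH_\al)\big).
\]

The set $K_\al\cap\bN_\al P$ has full measure in $K_\al$. Choose a compact
subset $W_\al$ of it with measure at least $1/2$, and put
$D_\al=SW_\al N^\al$.

\begin{lemma}\label{rankone}
If $F$ is moderate, $g\in D_\al$ and $Z\in\fa$, then
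\[
\int_{K_\al}\widetilde F(gk\exp Z)\,dk\le C\,\widetilde{\ck_\al F}(g\exp Z).
\]
\end{lemma}

\begin{proof}
Write $g=sk_1n$ with $s\in S$, $k_1\in W_\al$ and $n\in N^\al$. Then
$k_1\in y_1\exp(H_1)MN$, where $y_1\in\bN_\al$ and $H_1\in\fa$ lie in fixed
compact sets. Thus
\[
\widetilde{\ck_\al F}(g\exp Z)=\ck_\al F\big(sy_1\exp(H_1+Z)\big).
\]

The groups $K_\al$ and $A$ normalize $N^\al$, so the integral in the statement
equals $\int_{K_\al}\widetilde F(sk\exp Z)\,dk$. For $y\in\bN_\al$ we have
$\HH(y)=t(y)H_\al$ with $t(y)\ge0$. Since $\al$ is simple, $\rho$ agrees on
$H_\al$ with the corresponding half sum for the Levi factor. By the rank one
version of \eqref{Kavg}, the integral is therefore a constant multiple of
\[
\int_{\bN_\al}F\big(sy\exp(Z-t(y)H_\al)\big)\,e^{-2t(y)}\,dy .
\]

Let $|\cdot|$ be a homogeneous norm on $\bN_\al$, and let $\ell$ be the
homogeneous dimension. The explicit rank one formula for the Iwasawa
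projection \cite[Chapter IV, \S6]{Hel} gives $e^{t(y)}\approx(1+|y|)^\ell$.
Consequently, if $h\le t(y)<h+1$, then $y_1^{-1}y$ lies in a fixed dilate of
$Q_\al$ of measure at most $Ce^h$. As $F$ is moderate, this part of the
integral is at most
\[
Ce^{-2h}e^h\,\cm_\al F\big(sy_1\exp(H_1+Z-hH_\al)\big).
\]
Summation over $h\ge0$ completes the proof.
\end{proof}

The longest element $w_0$ of the Weyl group has length $d$. Fix simple roots
$\beta_d,\dots,\beta_1$ whose reflections, in this order, form a reduced
expression of $w_0$.

\begin{lemma}\label{walk}
If $F$ is moderate, $s\in S$, $y_0\in Q$ and $Z\in\fa$, then
\[
\int_K\widetilde F(sk\exp Z)\,dk\le
C\,\cm_0\ck_{\beta_1}\cdots\ck_{\beta_d}F(sy_0\exp Z).
\]
\end{lemma}

\begin{proof}
Let $k_d\in K$ and $\omega_j\in K_{\beta_j}$, $1\le j\le d$, be independent
and Haar distributed. Define $k_{j-1}=k_j\omega_j$ for $j=d,\dots,1$.

We claim that the law of $\omega_d\cdots\omega_1$ is absolutely continuous on
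$K$. Indeed, $K_{\beta_d}\cdots K_{\beta_1}P=P_{\beta_d}\cdots P_{\beta_1}$
contains the open set $Pw_0P$. By Sard's theorem, the product map
$K_{\beta_d}\times\dots\times K_{\beta_1}\to K$ is a submersion at some point.
Being real analytic, it is a submersion almost everywhere on some connected
component. The group $M$ meets every component of each $K_{\beta_j}$, so the
same holds on all components. This proves the claim.

It follows that there is a compact set $Q'\subset\bN$ such that, for every
value of $k_d$, we have $k_0\in W_0:=\kappa(Q')M$ with conditional probability
at least $1-2^{-d-1}$.

Each $k_j$ is Haar distributed, so almost surely
$k_j\in\bN P\subset SK_{\beta_j}N^{\beta_j}$. Write $k_j=s'k'n'$ accordingly.
Then $k_{j-1}\in D_{\beta_j}$ as soon as $k'\omega_j\in W_{\beta_j}$. Given
$k_d,\dots,k_j$, this happens with probability at least $1/2$. Hence, given
$k_d$, the event
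\[
\mathcal E=\{k_0\in W_0\}\cap\bigcap_{j=1}^d\{k_{j-1}\in D_{\beta_j}\}
\]
almost surely has conditional probability at least
$2^{-d}-2^{-d-1}=2^{-d-1}$. Therefore
\[
\int_K\widetilde F(sk\exp Z)\,dk\le
2^{d+1}\,\mathbb E\big[\chi_{\mathcal E}\,\widetilde F(sk_d\exp Z)\big].
\]

The variables $k_0,\omega_1,\dots,\omega_d$ are also independent and Haar
distributed, and $k_j=k_{j-1}\omega_j^{-1}$. Moreover $sD_\al=D_\al$. We may
thus integrate out $\omega_d,\dots,\omega_1$ in turn, applying
Lemma~\ref{rankone} each time. With $F'=\ck_{\beta_1}\cdots\ck_{\beta_d}F$,
which is moderate, the expectation is at most
\[
C\int_{W_0}\widetilde{F'}(sk\exp Z)\,dk
\le C\int_{Q'}F'(sy\exp Z)\,dy\le C\,\cm_0F'(sy_0\exp Z).
\qedhere
\]
\end{proof}

\subsection{The proof of the endpoint estimate}

\begin{proof}[\textbf{Proof of Theorem \ref{maximal}}]
We may assume that $U$ is a Borel set of finite measure. Balls of radius less
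than one give an operator of weak type $(1,1)$, by the Vitali covering lemma.
It is thus enough to consider balls of radius at least one.

Let $f=\chi_U$ and $F^*=\cm_0\cm_{\beta_1}\cdots\cm_{\beta_d}\mathcal Ff$. Then
\[
\|F^*\|_\infty\le C,\qquad \|F^*\|_{3/2}\le C|U|^{2/3}.
\]
For a $d$-tuple $h$ of nonnegative integers write $|h|=h_1+\dots+h_d$, and put
\[
\mathcal Tf(s)=\sum_he^{-|h|}\,
F^*\Big(s\exp\Big(-\sum_{j=1}^dh_jH_{\beta_j}\Big)\Big).
\]

Let $B=B(so,R)$ satisfy $R\ge1$ and $|B\cap U|>\la|B|$. By Lemmas~\ref{ball}
and \ref{walk}, the set $sQ\exp(\Delta_R)$ is contained in
$O=\{\mathcal Tf>c\la\}$. This set lies in $B(so,R+C)$, and by \eqref{volume}
its measure is comparable to $V_{R+C}$. Hence $B\subset\{\cm\chi_O>\theta\}$
for a fixed $\theta>0$. By \eqref{tauber}, the union of all such balls has
measure at most $C|O|$.

To estimate $|O|$ we split the sum, as in Bourgain's interpolation argument
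\cite{Bo}. Define $T$ by $e^T=C_1L^{d-1}/\la$, where $C_1$ is a large constant.
The terms with $|h|>T$ add up to at most $CT^{d-1}e^{-T}$, which is less than
$c\la/2$ if $C_1$ is large enough. By \eqref{shift}, the sum of the remaining
terms has $L^{3/2}$ norm at most
\[
C\sum_{|h|\le T}e^{|h|/3}\,|U|^{2/3}\le C\,T^{d-1}e^{T/3}|U|^{2/3}
\le C\la\,e^{4T/3}|U|^{2/3}.
\]
Chebyshev's inequality gives
$|O|\le Ce^{2T}|U|\le C\la^{-2}L^{2d-2}|U|$, which is the required estimate.

We now show that the exponent is sharp. Let $D$ be large, and put
$a=\exp(D\ee)$ and $\psi(k)=\rho(\HH(a^{-1}k))$. Then $|\psi|\le|\rho|D$, and
by \eqref{anker},
\[
\int_Ke^{-\psi(k)}\,dk=\varphi_2(a)\approx D^de^{-|\rho|D}.
\]
So there is an integer $j$, with $|j|\le|\rho|D+1$, such that the set
$W=\{\psi\le j\}\subset K$ satisfies
\begin{equation}\label{pigeon}
e^{-j}|W|\ge c\,D^{d-1}e^{-|\rho|D}.
\end{equation}

Take $R$ very large in terms of $D$, and let $U=K\exp(\Delta_R)o$. Integration
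in Cartan coordinates gives $|U|\approx V_R$ and
$|W\exp(\Delta_R)o|=|W||U|$. For $Z\in\Delta_R$ and $n$ in a compact subset of
$N$, the element $\exp(-Z)\,n\exp Z$ tends to the identity as $R\to\infty$.
Hence, uniformly for $k\in W$ and $Z\in\Delta_R$,
\[
\dist\big(ao,k\exp(Z)o\big)=|Z+\HH(a^{-1}k)|+o(1)
\le R+\tfrac12+\frac j{|\rho|}+o(1).
\]
Let $R'=R+1+j/|\rho|$. Then $B(ao,R')$ contains $W\exp(\Delta_R)o$, and its
volume is comparable to $e^{2j}|U|$. So the average of $\chi_U$ over this ball
exceeds $\la:=c\,e^{-2j}|W|$.

Since $U$ is $K$-invariant, the set $\{\cm\chi_U>\la\}$ contains $KB(ao,R')$,
and therefore also $K\exp(\Delta_{R'+D-1})o$. The measure of this last set is
comparable to $e^{2j+2|\rho|D}|U|$. By \eqref{pigeon},
\[
\la^2\,|\{\cm\chi_U>\la\}|\ge c\,e^{-2j}|W|^2e^{2|\rho|D}|U|
\ge c\,D^{2d-2}|U| .
\]
On the other hand, \eqref{pigeon} gives $\la\ge ce^{-2|\rho|D}$, so that
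$\log(e/\la)\le CD$. Letting $D\to\infty$, we conclude that no exponent
smaller than $2d-2$ is possible when $d\ge2$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{covering}}]
We use the selection procedure of \cite{CF} and \cite[Lemma 5.1]{GLPT}. Go
through the balls in any order, and keep a ball if at most half of it is
covered by the balls kept before. Let $\{B_j\}$ be the balls kept. Then
$O\subset\{\cm\chi_{\bigcup B_j}>1/2\}$, and \eqref{tauber} gives
$|O|\le C|\bigcup_jB_j|$.

The sets $E_j=B_j\setminus\bigcup_{i<j}B_i$ are disjoint, and
$|E_j|\ge|B_j|/2$. Let $U=\{\sum_j\chi_{B_j}>t\}$, and assume $|U|>0$. By
Theorem~\ref{maximal} and Lemma~\ref{integrate},
\[
t|U|\le\sum_j|B_j\cap U|\le2\int_O\cm\chi_U
\le C\,(|U||O|)^{1/2}\log^{d-1}\Big(e+\frac{|O|}{|U|}\Big).
\]
Solving for $|U|/|O|$ gives the stated bound.
\end{proof}

\end{document}
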